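\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
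\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\coef}{coef}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Darmon cycles and Selmer groups of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight $k\geq 2$ whose level is exactly divisible by an odd prime $p$, and let $K$ be a real quadratic field satisfying the Heegner hypothesis. Generalizing Darmon's points, Rotger and Seveso attached to $f$ and $K$ a collection of local cohomology classes. They conjectured that these come from Selmer classes over the ring class fields of $K$, obey a reciprocity law, and span an eigenspace of the Selmer group whenever they are non-zero.

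We prove these conjectures, with one normalization corrected, for all weights and all ring class characters. On modular curves the result is unconditional, and we show that the classes do not all vanish. On compact Shimura curves it requires the non-vanishing of one auxiliary period. For $k=2$ we obtain an analogue for Darmon points of Kolyvagin's bound on the rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of even weight $k=2m_0+2\geq 2$ on $\Gamma_0(N)$ and let $p$ be an odd prime dividing $N$ exactly once. Let $V$ be the self-dual twist of a $p$-adic Galois representation attached to $f$. For a number field $H$, write $\Sel(H,V)$ for the Bloch--Kato Selmer group, which is the group called $\mathrm{MW}_{st}$ in \cite{RS}.

Let $K$ be a real quadratic field satisfying the following \emph{Heegner hypothesis}:
\begin{itemize}
\item The discriminant $D_K$ is prime to $N$, and $p$ is inert in $K$.
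\item $N=pN^+N^-$, where the primes dividing $N^+$ split in $K$ and $N^-$ is a product of an even number of distinct inert primes.
\end{itemize}

For every ring class character $\chi$ of conductor prime to $N$, the function $L(f/K,\chi,s)$ then vanishes to odd order at $s=k/2$. No general construction of algebraic cycles explaining these zeros is known. Darmon \cite{Dar} for $k=2$ and $N^-=1$, Greenberg \cite{Gr} for $k=2$, and Rotger and Seveso \cite{RS} in general, defined instead \emph{local} classes $s_\Psi\in H^1_f(K_p,V)$ by $p$-adic integration along closed geodesics. They are indexed by the optimal embeddings $\Psi$ of orders $\cO\subset K$, on which the narrow class group $\Pic^+(\cO)$ acts. Let $H_\cO$ be the narrow ring class field and $\rec$ the Artin map, and fix $H_\cO\subset K_p$. Conjectures 5.8 and 5.9 of \cite{RS} make the following predictions.
\begin{itemize}
\item[(A)] There is a class $\underline{s}_\Psi\in\Sel(H_\cO,V)$ such that
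\[
\res_p(\rec(\fa)^{-1}\underline{s}_\Psi)=s_{\fa\star\Psi}\qquad\text{for all }\fa\in\Pic^+(\cO).
\]
\item[(B)] If $s_\chi:=\sum_\fa\chi(\fa)s_{\fa\star\Psi}$ is non-zero, then $\Sel(H_\cO,V)^\chi$ has dimension one and is spanned by a class restricting to $s_\chi$.
\end{itemize}

The equality of $\mathcal{L}$-invariants which was assumed in \cite{RS} has since been proved \cite{DG,Se2}. For genus characters, one Frobenius eigencomponent of $s_\chi$ was compared with classical Heegner points and cycles by Bertolini and Darmon \cite{BD}, Seveso \cite{Se1}, and Greenberg, Seveso and Shahabi \cite{GSS}. For general $\chi$ the closest result is that of Darmon and Rotger \cite{DR2}, which relies on work of Bertolini, Seveso and Venerucci \cite{BSV2}. It concerns elliptic curves with irreducible $p$-torsion and assumes a non-vanishing hypothesis. It shows that one Frobenius eigencomponent of $s_\chi$ comes from a Selmer class, and so bounds the Selmer group from below. It does not locate the line spanned by $s_\chi$ in the plane $H^1_f(K_p,V)$, and it gives no upper bound.

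The first goal of this paper is to construct global classes which play, for a real quadratic field, the role of generalized Heegner cycles. If $K$ were imaginary, one could twist $\chi$ by characters of infinity type $(j,-j)$. For real $K$ the fundamental unit prevents this. Modulo $p^n$, however, the obstruction disappears once ramification is allowed at a suitable prime $\ell\equiv1\pmod{p^n}$. In \S\ref{S2} we let $n$ grow and obtain a $p$-adic $L$-function of the weight and of $j$ whose linear term is the whole of $s_\chi$. In \S\ref{S3} we show that characters modulo $p^n$ of this kind have theta series of weight $j+1$ and level prime to $p$. In \S\ref{S4} we feed two such series into the diagonal cycle construction. The outcome, Theorem \ref{global}, is an analogue of the formula of \cite{BDP}.

The second and main goal is Theorem \ref{main}, which states that \emph{(A) and (B) hold for all $k$ and all $\chi$}, provided that one auxiliary geodesic period is non-zero. This proviso is hypothesis (NV) of \S\ref{S23}. It depends on $\chi$ only through its sign, and it always holds when $N^-=1$. No condition is imposed on the residual representation. For one of the two signs of $a_p(f)$, the class of \cite{RS} must be corrected by a factor $\sqrt{D_K}$; see Remark \ref{normalization}.

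The proof occupies \S\ref{S5} and \S\ref{S6}. Theorem \ref{global} forces the $p$-adic $L$-function to vanish where a certain Selmer group jumps, and a comparison of tangent directions then places $s_\chi$ in the image of the Selmer group. The same holds along every tame deformation of $\chi$, and this implies (B).

Several ideas are borrowed. Limits over varying auxiliary primes are taken as in Sweeting's work \cite{Sw}, and $L$-functions of tame variables appear in \cite{KN}. Deforming a Selmer group along tame ring class characters, and computing the obstruction from a primitive of a cup product, is the main device in the $p$-converse theorem announced by OpenAI, where $K$ is imaginary; see \cite[\S1.2.2]{BT}. Lemma \ref{tame} is a variant of it. The relation between intersections of geodesics and products of theta series is found in weight two in \cite{DHRV}. The use of diagonal classes attached to two theta series of $K$ comes from \cite{DR2,BSV2}. The weight derivative in Proposition \ref{linear} is due to \cite{BD,Se1,GSS}, and its Galois counterpart in \S\ref{S51} is close to \cite{Cz,Ve}.

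The last section treats two particular cases. For $N^-=1$ we prove (NV), and we show that $s_\chi\neq0$ for some $\chi$ of each sign. For $k=2$ we spell out the consequences for elliptic curves. We do not prove that the Selmer classes come from algebraic cycles, nor the Gross--Zagier type Conjecture 5.10 of \cite{RS}.

\section{Darmon cycles in families}\label{S2}

Throughout, $E\supset K_p$ is a finite extension of $\Q_p$, enlarged when necessary, and $\oo$ is its ring of integers. A bar denotes the action of the non-trivial automorphism of $K$, also on characters and cohomology classes. We identify $K_p\otimes E$ with $E\times E$ by $z\mapsto(z,\bar z)$.

Idele class characters are viewed as Galois characters by sending uniformizers to geometric Frobenius elements. Thus the character $z^a\bar z^b$ of $K_p^\times$ has Sen weights $(a,b)$, and $\chi_{\rm cyc}$ has weights $(1,1)$. The map $\rec$ keeps its usual arithmetic normalization, so that $H^1(K,V\otimes\chi)=H^1(H_\cO,V)^\chi$.

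\subsection{Darmon cohomology classes}\label{S21}

Let $\cB$ be the quaternion algebra of discriminant $N^-$ and $\cR\subset\cB$ an Eichler order of level $N^+$. Let $\Gamma_0\subset\Gamma$ be the groups of elements of norm one in $\cR$ and $\cR[1/p]$, and identify $\cR\otimes\Z_p$ with $\mathrm{M}_2(\Z_p)$. Let $\bP_{2m}$ be the space of $E$-valued homogeneous polynomials of degree $2m$ on $\Q_p^2$, twisted so that the centre acts trivially. Let $\Div$ be the group of divisors on $K_p\setminus\Q_p$, and for $\tau\in K_p\setminus\Q_p$ put $z_\tau(X,Y)=X-\tau Y$.

Fix a sign $w_\infty$. By \cite[Theorem 3.5]{RS}, $f$ determines up to a scalar a class $c_f\in H^1(\Gamma,\mathcal{D}^0)$ of sign $w_\infty$. Here $\mathcal{D}^0$ consists of the distributions on locally analytic homogeneous functions of degree $2m_0$ which kill $\bP_{2m_0}$. Pairing $c_f$ with the functions $P\log(z_{\tau_2}/z_{\tau_1})$ and $P\ord(z_{\tau_2}/z_{\tau_1})$ gives two linear forms $\Phi^{\log}$, $\Phi^{\ord}$ on $H_1(\Gamma,\Div^0\otimes\bP_{2m_0})$. By \cite[Lemma 3.10, Theorem 3.11, Corollary 3.13]{RS}, this group surjects onto $H_1(\Gamma,\Div\otimes\bP_{2m_0})$, and exactly one combination $\Phi^{\log}+a\Phi^{\ord}$ factors through the quotient. We call it $\AJ$.

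Let $\Psi:\cO\to\cR$ be an optimal embedding of an order of conductor prime to $p$. Every embedding considered in \cite{RS} is conjugate to one of these under $\Gamma$ and the Atkin--Lehner element at $p$, and the latter only changes a sign. Attached to $\Psi$ are:
\begin{itemize}
\item the fixed point $\tau_\Psi\in K_p\setminus\Q_p$ on whose tangent space $z\in K^\times$ acts by $z/\bar z$;
\item the quadratic form $P_\Psi$ associated with $\Psi(\sqrt{D_K})$, which has coefficients in $\Q_p$;
\item the image $\gamma_\Psi\in\Gamma_0$ of the smallest unit $u>1$ of $\cO$ of norm one.
\end{itemize}

The space $D_{\rm st}(V|_{K_p})^{N=0,\varphi=1/p}$ is a line over $E$; let $\mathbf{e}$ be a basis. Then $\mathbf{e}$ is a basis of $D_{\rm dR}(V|_{K_p})/\Fil^0$ over $K_p\otimes E$, and the Bloch--Kato exponential identifies this quotient with $H^1_f(K_p,V)=H^1_{st}(K_p,V)$.

\begin{definition}
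The \emph{Darmon class} of $\Psi$ is $s_\Psi:=\exp(J_\Psi\mathbf{e})$, where
\[
J_\Psi:=\big(\AJ(\gamma_\Psi\otimes\tau_\Psi\otimes P_\Psi^{m_0}),\ \AJ(\gamma_\Psi\otimes\bar\tau_\Psi\otimes P_\Psi^{m_0})\big)\in E\times E=K_p\otimes E.
\]
\end{definition}

\begin{remark}\label{normalization}
In \cite{RS} the cycle is multiplied by $D_K^{-m_0/2}\in K_p$, and $\mathbf{e}$ is replaced by a vector defined over $\Q_p$, that is, by $\sqrt{D_K}\,\mathbf{e}$ when $a_p(f)<0$. Up to a scalar, this gives our class if $a_p(f)=(-p)^{m_0}$, and $\exp(\sqrt{D_K}J_\Psi\mathbf{e})$ otherwise. In the second case the extra factor has to be removed: by Theorem \ref{main}, both versions of $s_\chi$ can be global only if a coordinate of $\sum\chi(\fa)J_{\fa\star\Psi}$ vanishes. For $k=2$ our normalization gives Darmon's points. We have also oriented $\gamma_\Psi$ so that it commutes with conjugation, as \cite[Lemma 5.2]{RS} requires.
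\end{remark}

\subsection{Toric cycles}\label{S22}

Fix $K\subset\cB$ with $\cO_K\subset\cR$. Identify $\Z_p^2$ with $\cO_{K_p}$ so that $K_p$ acts by multiplication, and let $z:\Q_p^2\to E$ be the resulting linear form. Let $T\subset G$ be the quotients of $K^\times\subset\cB^\times$ by the centre, viewed as algebraic groups, and put
\[
Y:=\Gamma_0\backslash\mathcal{H}=G(\Q)\backslash\mathcal{H}^\pm\times G(\A_f)/\hat\cR^\times .
\]
A $\mathrm{PGL}_2(\Z_p)$-module defines a local system on $Y$. Choose a point $\tau_\infty$ on the geodesic preserved by $T(\R)$.

Let $g\in G(\A_f)$ have trivial component at $p$, and put $\cO=K\cap g\hat\cR g^{-1}$. The space $T(\Q)\backslash T(\A)/\hat\cO^\times$ is a union of oriented circles indexed by $\Pic^+(\cO)$. It maps to $Y$ by $u\mapsto(u_\infty\tau_\infty,u_fg)$. The circle indexed by $\fa$ is the closed geodesic of an optimal embedding, denoted $\fa\star\Psi$; this fixes the direction of the action $\star$. Every $\Psi$ arises from some $g$.

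Let $\xi$ be a character of $T(\Q)\backslash T(\A)$ of finite order which is trivial on $\hat\cO^\times$ away from $p$. Let $\phi$ be a vector in a coefficient module on which $\cO_{K_p}^\times$ acts by $\xi^{-1}$. The section $u\mapsto\xi(u)\phi$ defines a cycle
\begin{equation}\label{cycle}
y(g,\xi,\phi)=\sum_{\fa}\xi(u_\fa)\,\gamma_{\fa\star\Psi}\otimes k_\fa\phi,
\end{equation}
where $u_\fa$ represents $\fa$ and $k_\fa\in\GL_2(\Z_p)$ conjugates the fixed embedding to $\fa\star\Psi$. Complex conjugation on $Y$ multiplies this cycle by the \emph{sign} $\xi_\infty(-1,1)$ of $\xi$. In particular $s_\chi=0$ unless $\chi$ has sign $w_\infty$.

\subsection{The Coleman family}\label{S23}

Since $f$ is new and has non-critical slope $m_0$, there is a small closed disc $\mathcal{W}$ about $0$ carrying a Coleman family $f_x$ with $f_0=f$. We write its weight as $2m+2$, where $m=m_0+x$. Its $U_p$-eigenvalue $\alpha_x$ has valuation $m_0$. Call $x\in\mathcal{W}$ \emph{classical} if it is a positive integer divisible by $p^2-1$. Then $f_x$ is a $p$-stabilization of a newform $f_x^\circ$ of level $N/p$, whose other root at $p$ is $\beta_x=p^{2m+1}/\alpha_x$.

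Let $\delta_x$ be the character of $\Q_p^\times$ with $\delta_x(p)=\alpha_x$ and $\delta_x(a)=a^{m_0}\langle a\rangle^x$ on units. The self-dual twists $V_x$ of the Galois representations of the $f_x$ form a family with a free stable lattice. By \cite[\S6]{KPX} this family is triangulated at $p$:
\begin{equation}\label{tri}
0\to\mathscr{R}(\delta_x\chi_{\rm cyc})\to D_{\rm rig}(V_x)\to\mathscr{R}(\delta_x^{-1})\to0 .
\end{equation}
At $x=0$ the submodule corresponds to the kernel of the monodromy operator.

Let $I_x$ be the space of locally analytic functions on $\Q_p^2\setminus\{0\}$ with $\phi(av)=\delta_x(a)^2\phi(v)$. The group $\mathrm{PGL}_2(\Q_p)$ acts by $(b\phi)(v)=\delta_x(\det b)\phi(b^{-1}v)$. Let $\cA_x\subset I_x$ be the Banach space of functions which are analytic on each residue class of $\cO_{K_p}^\times$ modulo $p$, and let $\cA_x^\circ$ be its unit ball.

For $r$ prime to $N/p$, let $\hat\cR(r)$ be the set of elements of $\hat\cR$ with norm in $r\hat\Z^\times$. The Hecke operator $T_r$ on $H_1(Y,\cA_x)$ is the sum over $b\in\hat\cR(r)/\hat\cR^\times$ of right translation by $b$, with coefficients transformed by
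\begin{equation}\label{slash}
\phi\mapsto\delta_x(r/\det b_p)\,\phi\circ b_p .
\end{equation}
In this formula $\phi$ is first restricted to $\cO_{K_p}^\times$ and extended by zero. Thus $T_{p^e}=U_p^e$.

We use the following known results. They combine the control theorem for overconvergent cohomology, multiplicity one, and the resolution of $I_x$ by compact inductions of $\cA_x$ found in \cite{KS}; see \cite[\S3]{GR} and also \cite{GSS}.

\begin{proposition}\label{family}
For $\mathcal{W}$ small enough and for either sign $w_\infty$, the following hold.
\begin{enumerate}
\item[(i)] There is a cocycle $\Phi_x:\Gamma\to I_x^*$, analytic in $x$, such that $\Phi_0$ takes values in $\mathcal{D}^0$ and represents $c_f$. Its image in $H^1(Y,\cA_x^*)$ is a non-zero eigenclass for $f_x$ of sign $w_\infty$.
\item[(ii)] Let $x$ be classical and let $v\in H_1(Y,\bP_{2m})$ be an eigenvector for $f_x^\circ$ of sign $w_\infty$. The generalized $f_x$-eigenspace of that sign in $H_1(Y,\cA_x)$ is the line spanned by $(U_p-\beta_x)v$, and $\Phi_x$ does not vanish on it.
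\end{enumerate}
\end{proposition}

We can now state the non-vanishing hypothesis.

\medskip
\noindent\textbf{Hypothesis (NV).} \emph{There are an element $g'$ as in \S\ref{S22} and a ring class character $\chi'$ of the corresponding order, of sign $-w_\infty$, such that
\[
y':=y(g',\chi',(z\bar z)^m)\in H_1(Y,\bP_{2m})
\]
has non-zero $f_x^\circ$-component for some classical $x\in\mathcal{W}$.}
\medskip

By Proposition \ref{family} for the sign $-w_\infty$, this component vanishes exactly at the classical zeros of an analytic function of $x$. So under (NV) we may shrink $\mathcal{W}$ and assume that it is non-zero for \emph{every} classical $x$. We assume this until the end of \S\ref{S6}.

\subsection{Patched characters}\label{S24}

Fix $g$, $\cO$ and a character $\chi$ of $\Pic^+(\cO)$ of sign $w_\infty$. By Tate's theorem on lifting projective representations, there is a character $\psi_0$ of finite order with $\psi_0/\bar\psi_0=\chi'/\chi$. After a Dirichlet twist it is unramified at $p$. Since $\chi'/\chi$ is totally odd, $\psi_0$ has mixed signature.

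Write $\cB=K\oplus K\jmath$, where $\vartheta=\jmath^2$ is an integer prime to $p$. Fix a prime $\ell_*\neq p$ inert in $K$. Let $S$ be a finite set of primes containing the divisors of $2\ell_*\vartheta ND_K$, outside which $g$ and $g'$ are units, $\psi_0$ is unramified, and $\cR$ coincides with $\cO_K\oplus\cO_K\jmath$.

Fix a non-principal ultrafilter on the positive integers. Limits in $n$ are taken along it, so every sequence in a compact space has a limit. Statements about $n$ are meant to hold on a set belonging to the ultrafilter. The letter $a_n$ denotes a sequence of integers tending to infinity, which we lower without comment, and $\equiv$ between sequences means congruence modulo $p^{a_n}$.

\begin{definition}
An \emph{auxiliary prime} is a sequence $\lambda=(\lambda_n)$ of degree one primes of $K$ whose norms $\ell_n\notin S$ tend to $1$ in $\Z_p$. A \emph{patched character of type $j$} consists of a finite set $Q$ of auxiliary primes with distinct norms and a sequence
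\[
\xi_n=\chi\,\bar\omega_n/\omega_n .
\]
Here $\omega_n$ is an idele class character of $K$ with values in $1+p\oo$ modulo $p^{a_n}$. It is unramified outside $p$ and the $\lambda_n$ for $\lambda\in Q$, and equals $\langle\bar z\rangle^j$ on $\cO_{K_p}^\times$.
\end{definition}

Let $Q_n$ be the set of the norms $\ell_n$, and put $\Sigma_n=S\cup Q_n$. The restriction of $\xi$ to $K_p^\times$ is the honest character $\langle z/\bar z\rangle^j$.

Patched characters can be deformed. Let $h_K$ be the narrow class number and $\epsilon$ the fundamental totally positive unit. For an auxiliary prime $\lambda$, choose surjections $\log_\lambda:(\cO_K/\lambda_n)^\times\to\Z/p^{a_n}$. For an ideal $\fa$ let $\alpha$ be a totally positive generator of $\fa^{h_K}$. If $\lim\log_\lambda\epsilon=0$ and $\lim\log_{\lambda_0}\epsilon\neq0$, the formulas
\[
\eta_\lambda(\fa)=\log_\lambda\alpha,\qquad
\eta_0(\fa)=\frac{1}{h_K}\Big(\frac{\log\bar\epsilon}{\log_{\lambda_0}\epsilon}\log_{\lambda_0}\alpha-\log\bar\alpha\Big)
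\]
define additive characters modulo $p^{a_n}$, the second with bounded denominators. Given $\xi$ of type $0$, we may add $\lambda_0,\lambda_1,\dots,\lambda_r$ to $Q$ and replace $\omega$ by
\begin{equation}\label{deform}
\omega\cdot\exp\Big(j\eta_0+\sum_{i=1}^r t_i\eta_{\lambda_i}\Big),\qquad |t_i|<|p|,\quad j\text{ small}.
\end{equation}
This gives a patched character $\xi_{j,t}$ of type $j$. If $j=0$ the prime $\lambda_0$ is not needed. Together with $x$, this family is defined over $\Lambda=\oo[[x/p^c,j/p^c,t_1/p,\dots,t_r/p]]$ for some $c$.

For $\ell\in Q_n$ identify $\cR\otimes\Z_\ell$ with $\mathrm{M}_2(\Z_\ell)$ by $\alpha+\beta\jmath\mapsto\mat{\alpha_1}{\beta_1}{\vartheta\beta_2}{\alpha_2}$, where the indices $1,2$ refer to $\lambda_n,\bar\lambda_n$. Let $g_n$ be obtained from $g$ by putting $\mat{\ell}{1}{0}{1}$ at each such $\ell$. Set
\[
\phi_{x,j}=(z\bar z)^{m_0}\langle z\rangle^{x+j}\langle\bar z\rangle^{x-j},\qquad
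y_n=y(g_n,\xi_n,\phi_{x,j})\in H_1(Y,\cA_x^\circ/p^{a_n}).
\]

\begin{definition}
Put $L_p(x,\xi):=\lim\Phi_x(y_n)$. If $\xi$ has type $0$, put
\[
J(\xi)=(J_1(\xi),J_2(\xi)):=\lim\sum_\fa\xi_n(\fa)J_{\fa\star\Psi_n},\qquad s(\xi):=\exp(J(\xi)\mathbf{e}),
\]
where $\Psi_n$ is the embedding attached to $g_n$.
\end{definition}

The cocycle $\Phi_x$ is bounded on $\Gamma_0\times\cA_x^\circ$, because $\Gamma_0$ is finitely generated. The next proof shows that the $J_\Psi$ are bounded too. So the limits exist, and in the family \eqref{deform} they are given by elements of $\Lambda[1/p]$. If $Q=\emptyset$ and $\xi=\chi$, then $s(\xi)=s_\chi$.

\begin{proposition}\label{linear}
Let $\xi$ have type $0$.
\begin{enumerate}
\item[(i)] In the family \eqref{deform},
\[
L_p(x,\xi_{j,t})=(x+j)J_1(\xi_{0,t})+(x-j)J_2(\xi_{0,t})\pmod{(x,j)^2}.
\]
\item[(ii)] Adding a prime $\lambda$ to $Q$ without changing $\omega$ multiplies $J(\xi)$ by a unit times $\det(\mathrm{Fr}_\lambda-1\mid V\otimes\xi)$.
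\end{enumerate}
\end{proposition}

\begin{proof}
Let $\log_*$ be the branch of the logarithm with $\log_*p=\alpha_0^{-1}\frac{d\alpha_x}{dx}(0)$. For $P\in\bP_{2m_0}$, the function $P\cdot(1+2x\log_*z_\tau)$ belongs to $I_x$ modulo $x^2$. It depends $\Gamma$-equivariantly on $(\tau,P)$ up to $x\bP_{2m_0}$, and $\Phi_0$ kills $\bP_{2m_0}$. Hence
\begin{equation}\label{ctilde}
\tilde c(\gamma)(\tau\otimes P):=\frac{1}{2x}\,\Phi_x(\gamma)\big(P\cdot(1+2x\log_*z_\tau)\big)\Big|_{x=0}
\end{equation}
is a cocycle. On divisors of degree zero it induces $\Phi^{\log}+a\Phi^{\ord}$ for some $a$, so it represents $\AJ$.

Modulo $(x,j)^2$ and $(x,j)\bP_{2m_0}$, the coefficient $k_\fa\phi_{x,j}$ in \eqref{cycle} equals
\[
P^{m_0}\big(1+(x+j)\log_*z_\tau+(x-j)\log_*z_{\bar\tau}\big),
\]
where $P$ and $\tau$ are attached to $\fa\star\Psi_n$. (We rescale all the $P_\Psi$ by one constant, so that the fixed embedding has form $z\bar z$.) This gives (i).

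For (ii), the $\ell+1$ neighbours in the tree at $\ell$ give the usual relation
\[
\ell^{-m_0}a_\ell(f)J_\Psi=J_{\lambda\star\Psi}+J_{\bar\lambda\star\Psi}+\sum_{\Psi'}J_{\Psi'},
\]
where $\Psi'$ runs over the classes above $\Psi$ whose conductor is $\ell$ times larger. So $J(\xi)$ is multiplied by $\mathrm{tr}(\mathrm{Fr}_\lambda\mid V)-\xi(\lambda)-\xi(\lambda)^{-1}$, and $\det(\mathrm{Fr}_\lambda\mid V)=\lim\ell_n=1$.
\end{proof}

\subsection{Patched Galois cohomology}\label{S25}

Let $W=V_x\otimes\xi$. It is a representation of the ultrapower $\bG$ of $G_K$, and $W^*(1)=V_x\otimes\bar\xi$. For a lattice $\mathsf{T}\subset V_x$ put
\[
H^i(\Sigma,W):=\Big(\varprojlim_a\ \lim_n H^i\big(G_{K,\Sigma_n},\mathsf{T}/p^a\otimes\xi_n\big)\Big)[1/p],
\]
where the inner limit is an ultraproduct. A class in degree one is represented, after scaling, by a sequence of cocycles modulo $p^{a_n}$. It therefore gives a bounded cocycle on $\bG$, which is a coboundary only if the class is zero.

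The residual representation is fixed and $\#\Sigma_n$ is constant. Hence the minimal complexes of free modules computing these groups have bounded ranks. Taking limits of their matrices in a family \eqref{deform}, we obtain a complex of finite free $\Lambda$-modules in degrees $0,1,2$. It computes $H^i(\Sigma,W)$ after any specialization, and it maps to the complex computing $H^i(K_p,W)$.

Call $W$ \emph{regular} if $H^0(K_v,W)=0$ for all $v$ above $S$ and for $v=\lambda,\bar\lambda$ with $\lambda\in Q$. This condition is Zariski open. By purity it holds for $V\otimes\chi$ with $Q=\emptyset$. Adding to $Q$ a prime with $\det(\mathrm{Fr}_\lambda-1\mid W)\neq0$ preserves regularity and does not change $H^1(\Sigma,W)$.

Let $W$ be regular. Then its local cohomology vanishes at the primes of $\Sigma$ other than $p$. The space $H^1(K_p,W)$ has dimension $4$ and carries the non-degenerate symmetric form $(c,c')=\mathrm{inv}(c\cup\bar c')$. The Poitou--Tate sequences consist of finite groups of bounded order, so they pass to the limit. They give:
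\begin{equation}\label{PT}
\begin{array}{l}
\text{the image $\sL$ of $\res_p:H^1(\Sigma,W)\to H^1(K_p,W)$ is Lagrangian,}\\
\text{and the kernel $H^1_0(\Sigma,W)$ is dual to $H^2(\Sigma,W)$.}
\end{array}
\end{equation}
In particular, in a family the subspaces $\sL$ form a subbundle over the regular points where $H^1_0(\Sigma,W)=0$.

\section{Theta series modulo prime powers}\label{S3}

\subsection{Modularity}\label{S31}

Let $j\geq1$ be an integer and $\ff$ an ideal of $K$ prime to $p$. Consider an idele class character $\psi$, with values in $(\oo/p^b)^\times$ and of mixed signature, which admits $\ff$ as a modulus away from $p$ and equals $z^{-j}$ on $\cO_{K_p}^\times$. View it as a function on ideals prime to $\ff$ by setting $\psi(p\cO_K)=p^j\psi_p(p)$, and put
\[
\theta_\psi:=\sum_{(\fa,\ff)=1}\psi(\fa)q^{\Nm\fa}.
\]

\begin{proposition}\label{theta}
There is a constant $C$, independent of $b$, $\ff$ and $\psi$, such that $\theta_\psi$ modulo $p^{b-C}$ is a cusp form of weight $j+1$ on $\Gamma_1(N')$, where $N'=(2\ell_*D_K\Nm\ff)^4$. It is an eigenform for the diamond and Hecke operators away from $pN'$, with the eigenvalues of $\Ind_K^\Q\psi$.
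\end{proposition}

\begin{proof}
The contribution of a narrow ideal class is a multiple of
\[
\theta=\sum_{\alpha\in\fb^+/\epsilon^\Z}\rho(\alpha)\alpha^jq^{\Nm\alpha/\Nm\fb}.
\]
Here $\fb^+$ is the set of totally positive elements of an ideal prime to $p\ff$, and $\rho$ is a character modulo $\ff$. Modulo $p^b$, the function $\rho(\alpha)\alpha^j$ is invariant under $\epsilon$. It is odd because $\psi$ has mixed signature.

Give $L=\fb\oplus\Z$ the form $\mathsf{q}(\alpha,y)=\Nm\alpha/\Nm\fb+\ell_*y^2$. This form has signature $(2,1)$ and is anisotropic at $\ell_*$. Up to isometry there are only $h_K$ such lattices. The automorphisms of $L$ in $\mathrm{SO}(2,1)^0$ form a cocompact Fuchsian group $\Gamma_L$ containing $\epsilon$. Let $\mathcal{M}$ be the tensor product of the module of functions $L/2\Nm\ff L\to\oo$ with the module of harmonic polynomials of degree $j$ on $L$ over $\oo$. A vector $v$ with $\mathsf{q}(v)>0$ defines an oriented geodesic $C_v$. Intersection numbers give a map
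\[
H_1(\Gamma_L,\mathcal{M})\to\oo[[q]],\qquad\gamma\otimes\phi\mapsto\sum_{\mathsf{q}(v)>0}\big([\tau,\gamma\tau]\cdot C_v\big)\,\phi(v)\,q^{\mathsf{q}(v)},
\]
and a compatible map modulo $p^b$. By Shintani's theorem, in the form of \cite[Theorem 1.1]{FM}, the image of the first map consists of cusp forms of weight $j+3/2$ which transform according to the Weil representation.

Take $\gamma=\epsilon$ and $\phi_\pm(\alpha,y)=(\pm1)^y\rho(\alpha)\alpha^j$. This is a cycle modulo $p^b$. The geodesic $C_{(\alpha,y)}$ crosses the axis of $\epsilon$ exactly when $\Nm\alpha>0$, and the sign of the crossing is that of $\alpha$. Vectors with $\alpha=0$ have coefficient zero. So the image of this cycle is $2\theta\Theta_\pm$, where $\Theta_\pm=\sum_y(\pm1)^yq^{\ell_*y^2}$.

The obstruction to lifting the cycle to characteristic zero lies in $H_0(\Gamma_L,\mathcal{M})$. The principal congruence subgroup of level $2\Nm\ff$ acts trivially on the first factor of $\mathcal{M}$. By strong approximation, its $p$-adic closure contains an open subgroup independent of $\ff$. The harmonic polynomials form a non-trivial irreducible representation, so $H_0(\Gamma_L,\mathcal{M})$ is killed by a fixed power $p^C$. Hence there are integral cusp forms $F_\pm$ with $F_\pm\equiv p^C\theta\Theta_\pm\pmod{p^b}$.

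The series $\Theta_\pm$ have constant term $1$, no zeros in $\mathcal{H}$, and no common zero at a cusp. So $F_+/\Theta_+$ and $F_-/\Theta_-$ are integral forms of weight $j+1$ on $Y_1(N')$, and at each cusp one of them is holomorphic and vanishes. They agree modulo $p^b$. They therefore define a cusp form over $\oo/p^b$ with expansion $p^C\theta$, which we can divide by $p^C$ by the $q$-expansion principle.

In the Weil representation the diamond operators act by scaling the periodic function, up to a quadratic character. Thus $\theta$ has character $\left(\frac{D_K}{\cdot}\right)\rho|_\Z$, as for Hecke's theta series. The Euler product of $\theta_\psi$ then gives the Hecke eigenvalues.
\end{proof}

\subsection{Rankin--Cohen brackets}\label{S32}

Call $(x,j)$ \emph{balanced} if $x$ is classical and $j>m$ is an integer divisible by $p^2-1$. Fix such a pair until the end of \S\ref{S4}. Constants may depend on it. Put
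\[
\mathsf{R}(r_1,r_2)=\sum_{i=0}^m(-1)^{m-i}\binom{m+j}{i}\binom{m-j}{m-i}r_1^ir_2^{m-i}.
\]
For cusp forms $F,F'$ of weight $j+1$ and level prime to $p$, put
\[
[F\otimes F']:=\sum_{p\nmid r_1}\sum_{r_2}r_1^{-j}a_{r_1}(F)\,a_{r_2}(F')\,\mathsf{R}(r_1,r_2)\,q^{r_1+r_2},
\]
and extend linearly. Up to sign, this is the $m$-th Rankin--Cohen bracket of $F'$ with the form $(q\frac{d}{dq})^{-j}F^{[p]}$ of weight $1-j$, where $F^{[p]}$ is the $p$-depletion of $F$. Let $X_1(N')(v)$ be the locus where the Hasse invariant has valuation at most $v$.

\begin{lemma}\label{bounded}
Fix $N_0\geq5$ prime to $p$. There are $v>0$ and $C$ with the following property. For every multiple $N'$ of $N_0$ prime to $p$ and every $\Omega\in S_{j+1}(\Gamma_1(N'),\oo)^{\otimes2}$, the series $[\Omega]$ is a form of weight $2m+2$ on $X_1(N')(v)$ of supremum norm at most $C$.
\end{lemma}

\begin{proof}
Regard $F$ as a differential with values in $\mathrm{Sym}^{j-1}$ of the Gauss--Manin connection. For small $v$, the quotient by the canonical subgroup is finite and flat of degree $p$ on $X_1(N')(v)$. Given a point $P$, let $P'$ run over the $p$ points with the same image, and put
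\[
\mathbf{F}(P)=\frac1p\sum_{P'}\int_{P'}^{P}F.
\]
The pair $(P,P')$ lies in the open tube of the logarithmic diagonal; near a cusp $q(P')/q(P)\in\mu_p$. In level $N_0$, the maximum principle places all these pairs in a closed tube of radius less than $1$. The connection is convergent, so the integrals are given by Taylor series and $|\mathbf{F}|\leq C|F|$. The same radius and constant serve in level $N'$. Indeed, that curve is log-\'etale over the curve of level $N_0$, and both the connection and the correspondence are pulled back.

On $q$-expansions, $\mathbf{F}$ is the primitive of $F^{[p]}$ without constant term. So its image in $\underline\omega^{1-j}$ is $\pm(j-1)!\,(q\frac d{dq})^{-j}F^{[p]}$. Finally, the bracket is a bidifferential operator which is already defined in level $N_0$.
\end{proof}

\subsection{Intersections of geodesics}\label{S33}

Let $b\in\mathrm{M}_2(\Z_p)$ have rank one modulo $p$, and let $\phi\in\cA_x$. Then $\phi\circ b$ is analytic on the complement in $\mathbb{P}^1$ of the residue disc of $\ker(b\bmod p)$. This complement contains the residue disc of $z=0$. Let $\coef(\phi\circ b)$ be the coefficient of $(z\bar z)^m$ in the expansion in powers of $z/\bar z$. It is integral on $\cA_x^\circ$. On polynomials, $\coef$ is a non-zero multiple of the invariant pairing with $(z\bar z)^m$.

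Define a linear form $\Int$ on $H_1(Y,\cA_x)$ as follows. Apply the correspondence $\hat\cR(p)$, transforming coefficients by \eqref{slash}. Then intersect with the geodesics of $y'$, weighted by $\chi'$, and contract the coefficients with $\coef$. This is the intersection pairing with a cycle with coefficients in the dual of $\cA_x^\circ$, so it also makes sense modulo $p^a$. The number $\Int(T_ry)$ is given by the same recipe, with $\hat\cR(p)$ replaced by the set of elements of $\hat\cR(pr)$ which are non-zero modulo $p$.

\begin{lemma}\label{int}
For $v$ as in Proposition \ref{family}, $\Int((U_p-\beta_x)v)\neq0$.
\end{lemma}

\begin{proof}
The class $v$ has polynomial coefficients. Hence the classical Hecke relations give $\Int(v)=(\alpha_x+\beta_x)(v\cdot y')$ and $\Int(U_pv)=((\alpha_x+\beta_x)^2-(p+1)p^{2m})(v\cdot y')$. The number in question is therefore $(\alpha_x^2-p^{2m})(v\cdot y')$. The first factor is non-zero because $m\neq m_0$. The second is non-zero by (NV), since the intersection pairing matches opposite signs.
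\end{proof}

Let $\xi$ be a patched character of type $j$. Omitting the index $n$, put
\[
\psi=\psi_0\omega,\qquad\psi'=\bar\chi'/\bar\psi,\qquad\text{so that}\qquad\psi\psi'=\xi^{-1},\quad\psi\bar\psi'=\chi'.
\]
Both $\psi\Nm^j$ and $\psi'$ are characters of the kind considered in \S\ref{S31}. Let $N_n$ be a large fixed power of the product of the primes in $\Sigma_n\setminus\{p\}$. By a \emph{theta pair} we mean a sequence of tensors
\[
\theta_{\psi\nu\Nm^j}(q^{d})\otimes\theta_{\psi'\nu^{-1}}(q^{d'})\in S_{j+1}(\Gamma_1(N_n),\oo/p^{a_n})^{\otimes2},
\]
where $\nu$ is a Dirichlet character composed with the norm. A theta pair is invariant under the diagonal action of the diamond operators.

\begin{proposition}\label{seesaw}
There are finitely many theta pairs $\Omega_{i,n}$, bounded sequences $c_{i,n}\in E$ and divisors $d_n$ of $N_n$ such that, for all $r$ prime to $S\setminus\{p\}$,
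\[
\Int(T_ry_n)\equiv\sum_ic_{i,n}\,a_{pd_nr}([\Omega_{i,n}]).
\]
\end{proposition}

\begin{proof}
An intersection point is a triple $(u,u',b)\in T(\A)\times T(\A)\times G(\Q)$, taken modulo $T(\Q)^2$ and the level groups. The condition is that $u^{-1}bu'$ fixes $\tau_\infty$ and lies in $g_n\hat\cR(pr)g'^{-1}$ modulo the centre. The point is weighted by $\xi(u)\chi'(u')$, by a sign, and by the factor $\coef$ at $p$. Writing $b=\alpha+\beta\jmath$, we have
\[
u^{-1}bu'=\frac{u'}{u}\,\alpha+\frac{\bar u'}{u}\,\beta\jmath,\qquad\xi(u)\chi'(u')=\psi\Big(\frac{u'}u\Big)\psi'\Big(\frac{\bar u'}u\Big).
\]
Modulo the centre, $(u,u')\mapsto(u'/u,\bar u'/u)$ identifies $T^2$ with the group of pairs of equal norm.

The element $\jmath$ acts on $\cO_{K_p}$ by $z\mapsto\varsigma\bar z$ for a unit $\varsigma$ of norm $\vartheta$. If $\alpha+\beta\jmath$ has rank one modulo $p$, then $\alpha$ and $\beta$ are both units. So only elements with $\alpha\beta\neq0$ contribute, and all relevant intersections are transverse. The double coset of such a $b$ has trivial stabilizer. It is determined by the rational numbers $r_1,r_2$ with
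\[
r_1+r_2=pr,\qquad(r_1:r_2)=(\Nm\alpha:-\vartheta\Nm\beta).
\]
By Hasse's norm theorem, a pair $(r_1,r_2)$ occurs if and only if it occurs everywhere locally.

The two geodesics in $\mathcal{H}^\pm$ cross exactly when $r_1,r_2>0$. The archimedean factor, multiplied by $\psi_\infty(\alpha)\psi'_\infty(\beta)$, is then a locally constant function of $r_1/pr\in(0,1)$, hence a constant $c_\infty$. Using the product formula for $\psi(\alpha)\psi'(\beta)$, we obtain
\[
\Int(T_ry_n)\equiv c_\infty\sum_{\substack{r_1+r_2=pr\\ r_1,r_2>0}}\ \prod_{v<\infty}O_v,\qquad O_v=\int\kappa_v(\alpha+\beta\jmath)\,\psi_v(\alpha)\psi'_v(\beta).
\]
The integral is over the pairs with $(\Nm\alpha,-\vartheta\Nm\beta)\in\mathrm{n}(g_ng'^{-1})\Z_v^\times\cdot(r_1,r_2)$, and the level groups have volume one. For $v\neq p$, $\kappa_v$ is the characteristic function of $g_n\cR_vg'^{-1}$.

Write $a_v^\psi(r)$ for the sum of $\psi(\fa)$ over the integral ideals of $K_v$ of norm $r\Z_v$ which are prime to the modulus. There are four cases.

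\emph{The case $v\notin\Sigma_n$.} The domain consists of one orbit of volume one for each pair of ideals of the right norms. So $O_v=a_v^\psi(r_1)a_v^{\psi'}(r_2)$.

\emph{The case $v=p$.} We have $\phi_{x,j}\circ b=(\alpha z+\varsigma\beta\bar z)^{m+j}(\bar\varsigma\bar\beta z+\bar\alpha\bar z)^{m-j}$. The binomial theorem gives
\[
\coef(\phi_{x,j}\circ b)=\varsigma^j\beta^j\bar\alpha^{-j}\,\mathsf{R}(\Nm\alpha,-\vartheta\Nm\beta),
\]
while $\psi_p(\alpha)\psi'_p(\beta)=\bar\alpha^j\beta^{-j}$. With the factor $(pr/\det b)^m$ from \eqref{slash}, we get $O_p=\varsigma^j\mathsf{R}(r_1,r_2)$ if $r_1$ and $r_2$ are $p$-adic units, and $O_p=0$ otherwise.

\emph{The case $v\in S\setminus\{p\}$.} Impose the equality of the two units $\Nm\alpha/r_1$ and $-\vartheta\Nm\beta/r_2$, both divided by $\mathrm{n}(g_ng'^{-1})$, by summing over the characters $\nu$ of $\Z_v^\times$. Only a fixed finite set of $\nu$ contributes. Write $\kappa_v$ as a finite sum of products of Schwartz functions of $\alpha$ and of $\beta$. Only their eigencomponents under the units of $K_v$ matter. Such an eigenfunction is a finite combination of dilates of the standard one, which is supported on the integers prime to the conductor. So $O_v$ is a combination, with bounded coefficients, of finitely many terms
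\begin{equation}\label{term}
\nu_v(r_2/r_1)\,a_v^{\psi\nu}(v^er_1)\,a_v^{\psi'\nu^{-1}}(v^{e'}r_2).
\end{equation}

\emph{The case $v=\ell\in Q_n$.} Here $\kappa_\ell$ detects the integral matrices whose rows are congruent modulo $\ell$, and $\mathrm{n}(g_n)=\ell$. On units, $\psi(\alpha)\psi'(\beta)=\mu(\alpha_1/\beta_2)$ for a character $\mu$ of $\mathbb{F}_\ell^\times$. Each pair of ideals gives an orbit of volume $\ell-1$. We split the domain in three.
\begin{itemize}
\item Suppose $\alpha_1$ and $\beta_2$ are units. The determinant is divisible by $\ell$, so the only condition is $\alpha_1\equiv\vartheta\beta_2\pmod\ell$. The contribution is $\mu(\vartheta)a_\ell^\psi(\ell r_1)a_\ell^{\psi'}(\ell r_2)$, for the moduli $\lambda$ and $\bar\lambda$.
\item Suppose $\alpha_1,\beta_2$ are not units but $\alpha_2,\beta_1$ are. The condition $\alpha_2\equiv\beta_1\pmod\ell$ says that $\alpha_1/\vartheta\beta_2\in-(r_1/r_2)(1+\ell\Z_\ell)$. The contribution is a unit times \eqref{term}, with $\nu=\mu^{-1}$, $e=e'=0$, and moduli $\bar\lambda$ and $\lambda$.
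\item Suppose no entry is a unit. The contribution is a multiple of $\sum_{a\in\mathbb{F}_\ell^\times}\mu(a)$. This tends to zero, because $\mu$ has bounded order modulo any fixed power of $p$, while $\ell\to1$.
\end{itemize}

Now multiply out the local factors. By the product formula for $\nu$, each resulting term is $\mathsf{R}(r_1,r_2)$ times a product of coefficients of $\theta_{\psi\nu}$ and $\theta_{\psi'\nu^{-1}}$. Their indices are multiples of $r_1$ and $r_2$ by rational numbers independent of $r$, with bounded exponents. Since $a_{r_1}(\theta_{\psi\nu})=r_1^{-j}a_{r_1}(\theta_{\psi\nu\Nm^j})$ for $p\nmid r_1$, the proposition follows on taking for $d_n$ a common numerator of those rational numbers.
\end{proof}

Let $\Delta_n$ be the $p$-Sylow subgroup of the group of diamond operators at the primes of $Q_n$. It acts freely on $X_1(N_n)$, because the ramification indices of the cusps over the level prime to $Q_n$ are prime to $p$. Hence $S_{j+1}(\Gamma_1(N_n),\oo)$ is a projective $\oo[\Delta_n]$-module. So every theta pair lifts to a $\Delta_n$-invariant tensor over $\oo$. We fix such lifts and keep the same notation for them. Then $[\Omega_{i,n}]$ is a form on $X_1(N_n)/\Delta_n$.

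Let $\pi_n$ be the composition of $U_{d_n}$, depletion at the primes of $S\setminus\{p\}$, and the trace which removes $Q_n$ from the level. It is a $p$-integral correspondence from $X_1(N_n)/\Delta_n$ to a fixed curve $X_1(N_0)$. \emph{The trace has degree prime to $p$}, since $p$ is odd and we have divided by $\Delta_n$. Let $e_f$ denote the projector onto the generalized eigenspace of $f_x$ for $U_p$ and the Hecke operators away from the level.

\begin{corollary}\label{nonzero}
If $L_p(x,\xi)\neq0$, then $\lim e_f\pi_n[\Omega_{i,n}]\neq0$ for some $i$.
\end{corollary}

\begin{proof}
Compute $H_*(Y,\cA_x)$ with a free resolution of finite type, on which $U_p$ acts compactly and the $T_r$ act integrally. Lift the $y_n$ to bounded chains, whose boundaries tend to zero. By Riesz theory there are polynomials $\mathsf{t}_l$, in $U_p$ and finitely many fixed $T_\ell$ with $\ell\notin S$, which converge in operator norm to an operator of finite rank inducing $e_f$. We may arrange this simultaneously on the chains and on the forms on $X_1(N_0)(v)$.

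Then $y_\infty=\lim e_fy_n$ is a cycle of sign $w_\infty$, and $\Phi_x(y_\infty)=L_p(x,\xi)\neq0$. By Proposition \ref{family} and Lemma \ref{int}, $\Int(y_\infty)\neq0$.

Let $F_n$ be the depletion of $U_pU_{d_n}\sum_ic_{i,n}[\Omega_{i,n}]$ at $S\setminus\{p\}$. Its character is trivial modulo $p^{a_n}$, so Proposition \ref{seesaw} gives
\[
\mathsf{t}_lF_n\equiv\sum_r\Int(T_r\mathsf{t}_ly_n)\,q^r .
\]
Let first $n$ and then $l$ tend to infinity. The right side tends, uniformly in $r$, to $\Int(y_\infty)$ times the depletion of $f_x$. The $q$-expansion norm is the supremum norm on the ordinary locus, and traces do not increase it. Hence $\mathsf{t}_l\mathrm{Tr}F_n$ tends to a unit multiple of the same non-zero form. By Lemma \ref{bounded} the forms $\mathrm{Tr}F_n$ are bounded on $X_1(N_0)(v)$, so $\mathsf{t}_l\mathrm{Tr}F_n\to e_f\mathrm{Tr}F_n$ uniformly in $n$. Thus $\lim e_f\mathrm{Tr}F_n\neq0$.
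\end{proof}

\section{Diagonal classes}\label{S4}

\subsection{Results from $p$-adic Hodge theory}\label{S41}

A theta pair need not lift to an eigenvector in characteristic zero. We therefore need statements which are uniform in the level. Write $D=D_{\rm cris}$ and $\mathbb{V}_a=\mathrm{Sym}^aR^1\pi_*\oo$, where $\pi$ is the universal elliptic curve over $Y'=Y_1(N')$ and $p\nmid N'$. We use the model of $Y'$ on which $q$-expansions are rational. Cohomology of varieties means geometric \'etale cohomology.

\smallskip
(a) \emph{There are constants $a$ and $C$, independent of $N'$, such that the comparison isomorphism maps $S_{j+1}(\Gamma_1(N'),\oo)$ into $H^1(Y',\mathbb{V}_{j-1})\otimes p^{-C}t^{-a}A_{\rm cris}$.}

Indeed, an integral cusp form defines an integral de Rham class on the Kuga--Sato variety of dimension $j$, which is smooth and proper over $\Z_p$ \cite[Appendix]{BDP}. By \cite[Theorems 1.8 and 5.7]{BMS}, the comparison map is obtained by tensoring with $A_{\rm cris}$ the maps
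\[
R\Gamma_{A_{\inf}}\to R\Gamma_{\text{pro\'et}}(\mathbb{A}_{\inf})\leftarrow R\Gamma_{\text{\'et}}\otimes A_{\inf},
\]
and the cohomology of the cone of the second map is killed by $[\varepsilon]-1$. So its denominators are bounded in terms of the dimension. The same holds for the projector onto $H^1(Y',\mathbb{V}_{j-1})$.

\smallskip
(b) (Kisin \cite[2.5.5, 2.6.2, 2.7.2]{Ki}.) \emph{Let $\rho$ be a representation of $G_{\Q_p}$ over a complete local Noetherian $\oo$-algebra with finite residue field. There is an $\oo$-flat quotient $R$ whose points with values in finite $E$-algebras are exactly those at which $\rho$ is crystalline of a given Hodge type. There is a finite projective $R[1/p]$-module $D(\rho)$ with a Frobenius, a filtration by direct summands, and a period map to $(\rho\,\hat\otimes\,t^{-a}A_{\rm cris})[1/p]$. These specialize at every such point to the usual ones.}

\smallskip
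For the third result, let $\Delta$ be a group of diamond operators acting freely on $Y'$. Put $Z=(Y'\times Y')/\Delta$ and $\mathcal{F}=\mathbb{V}_{j-1}\boxtimes\mathbb{V}_{j-1}(j)$. The diagonal $Y'/\Delta\subset Z$ is an affine curve, so there is an exact sequence
\[
H^1(Z,\mathcal{F})\to H^1(Y'/\Delta,\mathcal{F})\to H^2(Z,Y'/\Delta;\mathcal{F})\to H^2(Z,\mathcal{F})\to0,
\]
whose first term is torsion. Since $m<j$, there is a Clebsch--Gordan map $\mathcal{F}\to\mathbb{V}_{2m}(m+1)$ on the diagonal. Pushing out gives an extension of Galois modules, unramified outside $pN'$:
\begin{equation}\label{ext}
0\to H^1(Y'/\Delta,\mathbb{V}_{2m}(m+1))/\text{torsion}\to\mathbf{E}\to H^2(Z,\mathcal{F})\to0 .
\end{equation}
Invert $p$, and keep the cuspidal part of the quotient and the $f_x^\circ$-part of the submodule. For $\Delta=1$ the result is, by Poincar\'e duality, the Abel--Jacobi image of the generalized diagonal cycle of \cite{DR1}, and it is crystalline at $p$. For general $\Delta$ it is the $\Delta$-invariant part of that extension.

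A tensor $\Omega$ of two cusp forms is an element of $\Fil^j$ of the quotient. It has a unique lift to $\Fil^jD(\mathbf{E})$, because $j>m$. It has another lift given by the unique Frobenius-equivariant splitting. Let $\log_{\mathbf{E}}(\Omega)$ be their difference, and let $\log^-_{\mathbf{E}}(\Omega)$ be its component on which $\varphi=\beta_xp^{-m-1}$. This is the component seen by the quotient in \eqref{tri}. Coleman's description of de Rham cohomology \cite{Co} identifies that eigenspace with the image of $e_f$ on overconvergent forms.

\smallskip
(c) (The $p$-adic Gross--Zagier formula.) \emph{Let $\mathcal{E}$ be the Hecke operator which acts on a tensor of eigenforms as $\det(\beta_xp^{-m-1}-\varphi)$, computed on the corresponding four-dimensional constituent of $H^2(Z,\mathcal{F})$. Then}
\begin{equation}\label{GZ}
\log^-_{\mathbf{E}}(\mathcal{E}\Omega)=C_{x,j}\,e_f[\Omega],\qquad C_{x,j}\neq0\text{ independent of }N'.
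\end{equation}
This is \cite[Theorem 3.14]{DR1} when $f_x$ is ordinary; for finite slope see \cite[Theorem A]{BSV1} and \cite[Theorem 3.9]{Hu}. Those papers use $(q\frac d{dq})^{m-j}F^{[p]}\cdot F'$ in place of the bracket. Its overconvergent projection is $\binom{2m}{m}^{-1}[F\otimes F']$, because $\mathsf{R}(r,-r)=\binom{2m}{m}r^m$. Both sides of \eqref{GZ} vanish if the characters of $F$ and $F'$ are not inverse to each other.

\subsection{A global class}\label{S42}

\begin{theorem}\label{global}
Let $(x,j)$ be balanced, let $\xi$ be a patched character of type $j$, and assume $L_p(x,\xi)\neq0$. Then there is a class $\kappa\in H^1(\Sigma,V_x\otimes\xi)$ which is crystalline at $p$ and has non-zero image in $H^1(K_p,\mathscr{R}(\delta_x^{-1}\xi))$.
\end{theorem}

\begin{proof}
Let $\Omega_n$ be a theta pair provided by Corollary \ref{nonzero}. Choose a projection of $H^1(Y_1(N_0),\mathbb{V}_{2m}(m+1))$ onto a lattice $\mathsf{T}\subset V_x$ under which $\lim e_f\pi_n[\Omega_n]$ stays non-zero. Take \eqref{ext} for $N'=N_n$ and $\Delta=\Delta_n$, and push it out to $\mathsf{T}$ through $\pi_n$. We still call the result $\mathbf{E}$, and we omit the index $n$ from the modules below.

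\emph{Step 1: the Hecke algebra.} The two factors of $\Omega_n$ determine maximal ideals of the Hecke algebra away from $pN_n$. Their residual representations are absolutely irreducible, since they are induced from characters of mixed signature. Let $\mathbb{T}$ be the tensor product of the two localizations. It is finite, flat, local and reduced. Let $\mathbf{S}$ and $\mathbf{M}$ be the corresponding localizations of
\[
\big(S_{j+1}(\Gamma_1(N_n),\oo)^{\otimes2}\big)^{\Delta}\quad\text{and}\quad\big(H^1(Y',\mathbb{V}_{j-1})^{\otimes2}(j)\big)^{\Delta}.
\]
We may assume $\Omega_n\in\mathbf{S}$. The localized cohomology of $Y'\times Y'$ is torsion-free and concentrated in degree two. By the Hochschild--Serre spectral sequence, $\mathbf{M}$ is therefore a direct summand of $H^2(Z,\mathcal{F})$.

By \cite{Ca} there is a representation $\rho_n:G_\Q\to\GL_4(\mathbb{T})$ such that $\mathbf{M}=\rho_n\otimes_{\mathbb{T}}\mathbf{M}^0$ for a $\mathbb{T}$-module $\mathbf{M}^0$. Under the eigenvalue map $\mathbb{T}\to\oo/p^{a_n}$ of $\Omega_n$, it becomes
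\[
\Ind\psi\otimes\Ind\psi'=\Ind\xi_n\oplus\Ind\chi'.
\]
Let $R_1$ be the crystalline lifting ring, with Hodge--Tate weights $(-j,0,0,j)$, of the residual representation restricted to $G_{\Q_p}$. The maps $R_1\to\mathbb{T}\to\oo/p^{a_n}$ converge to an $\oo$-point $\rho_\infty$ of $R_1$.

\emph{Step 2: comparison of lattices.} The module $\Fil^jD$ of the universal representation is invertible over $R_1[1/p]$. Choose a section $v$ which does not vanish at $\rho_\infty$. Compose the period map with a coordinate on $R_1^4$ and a $\Z_p$-linear form $t^{-a}A_{\rm cris}\to\Z_p$, for large $a$. This gives an $R_1$-linear form $u$ on $D$. We can choose it so that $b:=u(v)\in R_1[1/p]$ does not vanish at $\rho_\infty$.

The form $u$ induces a $\mathbb{T}$-linear map $D(\mathbf{M})=D(\rho_n)\otimes\mathbf{M}^0\to\mathbf{M}^0[1/p]$. By (a), after multiplying $u$ by a constant independent of $n$, it maps $\mathbf{S}$ into $\mathbf{M}^0$. Since $\Fil^jD(\rho_n)$ has rank one,
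\begin{equation}\label{vu}
v\otimes u(\Omega)=b\,\Omega\qquad(\Omega\in\mathbf{S}).
\end{equation}
Pull $\mathbf{E}$ back along $1\otimes u:\rho_n\otimes_{\mathbb{T}}\mathbf{S}\to\mathbf{M}$. With $\mathbf{S}^*=\Hom(\mathbf{S},\oo)$, we get a class
\[
\tilde\kappa_n\in H^1(G_{\Q,\Sigma_n},\mathsf{T}\otimes\rho_n^\vee\otimes_{\mathbb{T}}\mathbf{S}^*),
\]
crystalline at $p$. Evaluation at $\Omega_n$ is a $\mathbb{T}$-linear map $\mathbf{S}^*\to\oo/p^{a_n}$. It sends $\tilde\kappa_n$ to a class $\kappa_n$ with coefficients in $\mathsf{T}/p^{a_n}\otimes(\Ind\xi_n\oplus\Ind\chi')^\vee$. By Shapiro's lemma, the first components of the $\kappa_n$ define $\kappa\in H^1(\Sigma,V_x\otimes\xi)$.

\emph{Step 3: the limit at $p$.} Let $R_2$ be the crystalline lifting ring of the block triangular representations of $G_{\Q_p}$ with constant submodule $\mathsf{T}$ and with quotient classified by $R_1$, lifting the split residual extension. Let $P$ be the characteristic polynomial of $\varphi$ on the quotient, and let $\tilde v$ be the lift of $v$ to $\Fil^j$. Then $P(\varphi)\tilde v$ lies in $D(V_x)\otimes R_2[1/p]$. Let $\Xi\in R_2[1/p]$ be its coordinate on the line $\varphi=\beta_xp^{-m-1}$. At a point where Frobenius splits the extension, $\Xi$ equals $P(\beta_xp^{-m-1})\log^-(v)$.

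A cocycle representing $\tilde\kappa_n$ defines a crystalline representation of this shape over the square-zero extension $\mathbb{T}\oplus\mathbf{S}^*$, which is flat over $\oo$. So we have ring homomorphisms
\[
R_2\to\mathbb{T}\oplus\mathbf{S}^*\to(\oo/p^{a_n})[\varepsilon].
\]
By \eqref{vu}, the first sends $\Xi$ to the linear form $\Omega\mapsto\log^-_{\mathbf{E}}(b\,\mathcal{E}\Omega)$. The compositions converge to an $\oo[\varepsilon]$-point of $R_2$, which is the local extension class $\kappa_\infty=\lim\res_p\kappa_n$. Hence $\kappa_\infty$ is crystalline. The element $\Xi$ does not depend on $n$, so \eqref{GZ} gives
\[
P_{\rho_\infty}(\beta_xp^{-m-1})\log^-_{\kappa_\infty}(v)=\lim\log^-_{\mathbf{E}}(b\,\mathcal{E}\Omega_n)=C_{x,j}\lim e_f\pi_n[b\,\Omega_n].
\]
Now $b\,\Omega_n\equiv b(\rho_\infty)\Omega_n$. By Lemma \ref{bounded}, the last limit is $b(\rho_\infty)\lim e_f\pi_n[\Omega_n]$, which is non-zero.

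At $\rho_\infty$ the vector $v$ lies in $D(\Ind\xi)$. So the Bloch--Kato logarithm of $\kappa$ has non-zero image in $D_{\rm dR}/\Fil^0$ of $\mathscr{R}(\delta_x^{-1}\xi)$. The exponential is functorial in $(\varphi,\Gamma)$-modules \cite{Na}. It is injective for this module, because the Frobenius eigenvalues $\pm\beta_xp^{-m-1}$ have complex absolute value $p^{-1/2}$. The theorem follows.
\end{proof}

\section{Variation of local and global conditions}\label{S5}

\subsection{The trianguline condition}\label{S51}

The Lagrangians of a split quadratic space of dimension $4$ form two families, each a projective line. Two distinct members of one family meet in zero, and members of opposite families meet in a line. Intersection with a fixed Lagrangian identifies the opposite family with the set of lines in it.

The restriction of $W=V_x\otimes\xi$ to $K_p$ depends only on $(x,j)$. Put
\[
\sG(x,j):=\ker\big(H^1(K_p,W)\to H^1(K_p,\mathscr{R}(\delta_x^{-1}\xi))\big).
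\]
For small $(x,j)\neq(0,0)$, the two graded pieces of \eqref{tri}, twisted by $\xi^{\pm1}$, have no $H^0$ and no $H^2$. So $\sG(x,j)$ is a Lagrangian. Its annihilator under Tate duality is the subspace $\sG^*(x,j)$ defined in the same way for $\xi^{-1}$.

Fix a direction $\vec v=(\dot x,\dot j)\neq0$. By \cite{KPX}, the cohomology of our $(\varphi,\Gamma)$-modules is computed by perfect complexes which commute with base change. So the $\sG(w\vec v)$ extend to a subbundle over a small disc in $w$. Let $\sG_{\vec v}$ be its fibre at $w=0$.

\begin{lemma}\label{limit}
$\sG_{\vec v}\cap H^1_f(K_p,V)=\{\exp((a_1,a_2)\mathbf{e}):(\dot x+\dot j)a_1+(\dot x-\dot j)a_2=0\}$.
\end{lemma}

\begin{proof}
All cohomology is over $K_p$, and we omit $\mathscr{R}$ from the notation. Let $\mu$ be the family of characters $\delta_x^{-1}\xi^{-1}$ of $K_p^\times$ over the $w$-disc. Then $\mu_0=(z\bar z)^{-m_0}$, so $H^0(\mu_0)$ is a line, spanned by a vector $\mathbf{e}^*$ dual to $\mathbf{e}$. Let $\dot\mu\in H^1(K_p,E)$ be the logarithmic derivative of $\mu$.

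The kernel of $w$ on $H^1(\mu)$ is spanned by the image $c^-$ of $\mathbf{e}^*$, and $c^-$ reduces to $\dot\mu\cup\mathbf{e}^*$ at $w=0$. The image of $\dot\mu$ in $H^1(K_p,\mathbb{C}_p\otimes E)$ is the derivative of the Sen weights. Therefore
\begin{equation}\label{expstar}
\exp^*(\dot\mu\cup\mathbf{e}^*)=\pm(\dot x+\dot j,\dot x-\dot j)\,\mathbf{e}^*\neq0 .
\end{equation}
In particular $c^-$ is not divisible by $w$, so it spans the torsion of $H^1(\mu)$. The same argument applies to $\delta_x^{-1}\xi$. By duality, $H^2(\delta_x\chi_{\rm cyc}\xi^{-1})$ is killed by $w$.

We claim that $c^-$ lifts to $H^1(V_x\otimes\xi^{-1})$. By the last remark, the obstruction may be computed at $w=0$. There it equals $\mathsf{c}\cup\dot\mu\cup\mathbf{e}^*$, where $\mathsf{c}$ is the class of the extension \eqref{tri}, and $\dot\mu=-\dot\delta-\dot\xi$. We have $\mathsf{c}\cup2\dot\delta=0$, because \eqref{tri} deforms with $x$. We also have $\mathsf{c}\cup\dot\xi=0$. Indeed, $\mathsf{c}$ is defined over $\Q_p$, the corestriction of $\dot\xi$ is zero, and corestriction is an isomorphism on the line $H^2(\delta_0^2\chi_{\rm cyc})$. This proves the claim.

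The sections of $\sG^*$ are the classes whose image in $H^1(\mu)$ is torsion. So the fibre of $\sG^*$ at $0$ maps onto the line spanned by $\dot\mu\cup\mathbf{e}^*$. The dual exponential of $V$ factors through $H^1(\mu_0)$, because $\Fil^0D_{\rm dR}(V)$ maps isomorphically to $D_{\rm dR}(\mu_0)$. The lemma now follows from \eqref{expstar} and the adjunction between $\exp$ and $\exp^*$.
\end{proof}

\subsection{Tame deformations}\label{S52}

Let $\xi$ have type $0$, assume that $W=V\otimes\xi$ is regular, and put $H=H^1(\Sigma,W)$. Let $\sigma=(\sigma_n)\in\bG$ satisfy $\chi_{\rm cyc}(\sigma)=1$. By Chebotarev's theorem there are auxiliary primes $\lambda$ outside $\Sigma$ whose Frobenius elements agree with $\sigma_n$ on any finitely many given sequences of locally constant functions on $G_K$. We then say that $\lambda$ \emph{has Frobenius} $\sigma$.

Let $\bG_1\subset\bG$ be the subgroup on which $\xi$, $\chi_{\rm cyc}$ and the Kummer cocycles of all $\Sigma_n$-units are trivial in the limit. It contains the closure of the second derived subgroup of $G_K$. The form $f$ has no complex multiplication, since $p$ divides $N$ exactly once. By \cite{Ri}, the Lie algebra of the image of $\bG_1$ in $\GL(V)$ therefore spans $\mathfrak{sl}(V)$, and the image of $G_K$ contains a scalar of infinite order.

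Call $\sigma\in\bG_1$ \emph{admissible} if $\sigma-1$ is invertible on $V$. If $\lambda$ has admissible Frobenius, then $\eta_\lambda$ is defined, and it is trivial on the decomposition groups at $\Sigma$.

There is also a prime $\lambda_0$ with $\lim\log_{\lambda_0}\epsilon\neq0$ and $\det(\mathrm{Fr}_{\lambda_0}-1\mid W)\neq0$. To find it, take $\sigma\in\ker\chi_{\rm cyc}$ on which the Kummer cocycle of $\epsilon$ is non-zero. Then multiply $\sigma$ by an element of $\bG_1$ to make $\mathrm{tr}(\sigma\mid V)\neq\xi(\sigma)+\xi(\sigma)^{-1}$.

\begin{lemma}\label{tame}
To each admissible $\sigma$ one can attach an alternating form $h_\sigma$ on $H$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\lambda_1,\dots,\lambda_r$ have admissible Frobenius elements $\sigma_i$. Let $c+\varepsilon c_1$ be a cocycle for the first order deformation of $W$ in a direction $t$ of \eqref{deform}. Then
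\[
(\res_pc_1,\res_pc')=\sum_iu_it_i\,h_{\sigma_i}(c,c')\qquad\text{for all }c'\in H,
\]
for constants $u_i\in h_K\Z_p^\times$.
\item[(ii)] If $\xi^2\neq1$, then for every non-zero $\zeta\in\bigwedge^2H$ the function $\sigma\mapsto h_\sigma(\zeta)$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute with cochains modulo $p^{a_n}$ having bounded denominators, and pass to the limit. Let $c$ and $c^*$ be cocycles for $W$ and $W^*(1)$. The local invariants of $c\cup c^*$ vanish away from $p$ by regularity, and at the unique prime above $p$ by reciprocity. Since the class group of $K$ is finite, $c\cup c^*=de$ for a bounded cochain $e$. Put
\[
B_\sigma(c,c^*)=e(\sigma)-\langle(\sigma-1)^{-1}c(\sigma),c^*(\sigma)\rangle .
\]
The cochain $e$ is unique up to coboundaries and Kummer cocycles of $\Sigma$-units, which vanish at $\sigma$. Changing $c$ or $c^*$ by a coboundary does not change $B_\sigma$. Exchanging $c$ and $c^*$ introduces one sign from the cup product and one from the alternating form on $V$, so $B_\sigma$ is symmetric. Put
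\[
h_\sigma(c,c')=B_\sigma(c,\bar c')-B_\sigma(c',\bar c).
\]

(i) Let $\eta=\sum t_i(\bar\eta_{\lambda_i}-\eta_{\lambda_i})$ and $c^*=\bar c'$. Since $dc_1=-\eta\cup c$, the cochain $c_1\cup c^*-\eta\cup e$ is a global $2$-cocycle. We add up its local invariants. At the primes of $\Sigma$ the character $\eta$ is trivial. So we get $(\res_pc_1,\res_pc')$ at $p$ and zero at the others.

At $\lambda_i$ we have $c=da$ with $a=(\sigma_i-1)^{-1}c(\sigma_i)$. The cocycle then equals
\[
(c_1-\eta\cup a)\cup c^*-\eta\cup(e-a\cup c^*).
\]
The first term is a cup product of two classes in local cohomology groups which vanish. The cocycle $e-a\cup c^*$ is unramified, with value $B_{\sigma_i}(c,\bar c')$ at Frobenius. Also, $\eta$ maps a generator of tame inertia to $t_ih_K$ times a unit. So the invariant is $-u_it_iB_{\sigma_i}(c,\bar c')$. Since $\bar\eta=-\eta$, transport of structure shows that the invariant at $\bar\lambda_i$ is $u_it_iB_{\sigma_i}(\bar c,c')$. This proves (i).

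(ii) Let $\bG_0$ be the kernel of $\bG_1$ acting on $V$. We claim that the image of the homomorphism
\[
\bG_0\to\Hom(H,V)^2,\qquad\tau\mapsto(X,X')=(c\mapsto c(\tau),\ c\mapsto\bar c(\tau))
\]
spans its target. The representations $V\otimes\xi$ and $V\otimes\bar\xi$ are absolutely irreducible, and they are not isomorphic because $\xi^2\neq1$. If the claim failed, some non-zero $c\in H$ would therefore vanish on $\bG_0$.

For $\tau$ in the kernel of $(V,\xi)$ and $\sigma\in\bG_1$, we would then have $(\sigma-1)c(\tau)=c([\sigma,\tau])=0$. Hence $c(\tau)=0$, and $c$ factors through the image of $(V,\xi)$. Multiply an element acting on $V$ as a scalar of infinite order by its conjugate under an element of $G_\Q\setminus G_K$. The product is central in the image and acts on $W$ by a scalar different from $1$. So $c$ is a coboundary, a contradiction. The claim follows, and the image of $\bG_0$, being a subgroup, is Zariski dense.

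Choose $\sigma_0\in\bG_1$ acting on $V$ as $\exp(A)$ with $A$ invertible, and let $\sigma=\sigma_0^{p^l}\tau$ with $\tau\in\bG_0$. The cochains $e$ are bounded, so as $l\to\infty$,
\[
p^lh_\sigma(c,c')\longrightarrow\langle A^{-1}Xc',X'c\rangle-\langle A^{-1}Xc,X'c'\rangle .
\]
Evaluated on $\zeta$, the right side is a non-zero polynomial in $(X,X')$. It is therefore non-zero for some $\tau$.
\end{proof}

\section{The global rationality of Darmon cycles}\label{S6}

Keep the hypotheses of the introduction. In particular $p$ is odd.

\begin{theorem}\label{main}
Assume \emph{(NV)}. Let $\Psi:\cO\to\cR$ be an optimal embedding of an order of conductor prime to $p$.
\begin{enumerate}
\item There is a class $\underline{s}_\Psi\in\Sel(H_\cO,V)$ such that $\res_p(\rec(\fa)^{-1}\underline{s}_\Psi)=s_{\fa\star\Psi}$ for all $\fa\in\Pic^+(\cO)$.
\item If $\chi$ is a character of $\Pic^+(\cO)$ with $s_\chi\neq0$, then $\res_p$ is an isomorphism
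\[
\Sel(H_\cO,V)^\chi\xrightarrow{\ \sim\ }E\cdot s_\chi .
\]
\end{enumerate}
\end{theorem}

We first prove two propositions. In both, $\xi$ is a patched character of type $0$ such that
\begin{equation}\label{standing}
W=V\otimes\xi\text{ is regular},\qquad\xi^2\neq1,\qquad s(\xi)\neq0 .
\end{equation}
By Proposition \ref{linear}(ii), adding to $Q$ the primes of \S\ref{S52} preserves these conditions. It also preserves $\sL$ and the line spanned by $s(\xi)$. We abbreviate $H^1_f(K_p,V)$ to $H^1_f$.

\begin{proposition}\label{stepA}
If $H^1_0(\Sigma,W)=0$, then $\sL\cap H^1_f=E\cdot s(\xi)$.
\end{proposition}

\begin{proof}
Add to $Q$ a prime $\lambda_0$, and then one prime $\lambda_1$ with admissible Frobenius $\sigma$. Consider the family in $(x,j,t)$. The ring $\Lambda_t=\oo[[t/p]][1/p]$ is a principal ideal domain. So for $x=j=0$, all but finitely many $t$ are regular with $H^1_0=0$, and the Lagrangians $\sL(t)$ extend to a morphism from $\mathrm{Spec}\,\Lambda_t$ to one of the two families. The tangent space of that family at $\sL$ is $\bigwedge^2\sL^*$. By Lemma \ref{tame}, the derivative at $t=0$ is $u_1h_\sigma$, and we may choose $\sigma$ to make it as large as we please.

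Call $\vec v=(\dot x,\dot j)$ \emph{rational} if $\dot j>\dot x>0$ are integers. Then $w\vec v$ is balanced for $w=(p^2-1)p^l$ with $l$ large. By Lemma \ref{limit}, the $\sG_{\vec v}$ lie in the family opposite to $H^1_f$. For rational $\vec v$ they form an infinite set without isolated points.

Suppose first that $\sL$ lies in the family of $H^1_f$. Let $(x,j)=w\vec v$ be small and balanced, and suppose that $L_p(x,\xi_{j,0})\neq0$. Let $F\subset H^1(K_p,V_x\otimes\xi_{j,t})$ be the Bloch--Kato subspace, which is a Lagrangian independent of $t$. For all small $t$, Theorem \ref{global} gives a class in $\sL(x,j,t)\cap F$ outside $\sG(x,j)$. So $F\neq\sG(x,j)$. But $F\cap\sG(x,j)\neq0$, because $D_{\rm dR}/\Fil^0$ of $\mathscr{R}(\delta_x^{-1}\xi)$ is a line. Hence $F$ is in the family opposite to $\sG(x,j)$, which is the family of $\sL(x,j,t)$.

It follows that $\sL(x,j,t)=F$ for all small $t$. This is impossible, since the derivative in $t$ is non-zero. So $L_p(x,\xi_{j,0})$ vanishes at all these points. By Proposition \ref{linear}, $J(\xi)=0$, contrary to \eqref{standing}.

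Thus $\sL$ lies in the family of the $\sG_{\vec v}$. Choose a coordinate on this family in which $\sL$ is $1$, while $0$ and $\infty$ are of the form $\sG_{\vec v}$ with $\vec v$ rational. This choice does not depend on $\sigma$. If $\sL(t)$ omitted $0$ and $\infty$, it would be a unit of $\oo[[t/p]]$, and its derivative at $0$ would have absolute value at most $|p|^{-1}$. We choose $\sigma$ so that this fails. A non-constant analytic map is open. So there are infinitely many regular points $t_0$ with $H^1_0=0$ at which $\sL(t_0)=\sG_{\vec v}$ for some rational $\vec v$.

Fix such a $t_0$. Near $(w,t)=(0,t_0)$, the equation $\sL(w\vec v,t)=\sG(w\vec v)$ is the vanishing of one analytic function, which is not identically zero on $w=0$. By the Weierstrass preparation theorem it has solutions $t(w)\to t_0$ as $w\to0$, defined over finite extensions of $E$. When $w\vec v$ is balanced, Theorem \ref{global} shows that $L_p$ vanishes at $(w\vec v,t(w))$. Divide by $w$ and let $w\to0$. Proposition \ref{linear} gives
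\[
(\dot x+\dot j)J_1(\xi_{0,t_0})+(\dot x-\dot j)J_2(\xi_{0,t_0})=0 .
\]
By Lemma \ref{limit}, this says that $s(\xi_{0,t_0})\in\sL(t_0)$. A non-zero element of $\Lambda_t$ has finitely many zeros, so the same holds for every $t$, including $t=0$. Since $\sL\cap H^1_f$ is a line, the proposition follows.
\end{proof}

\begin{proposition}\label{stepB}
$H^1_0(\Sigma,W)=0$.
\end{proposition}

\begin{proof}
Write $H_0\subset H$ for $H^1_0(\Sigma,W)\subset H^1(\Sigma,W)$, and suppose $d=\dim H_0>0$. By \eqref{PT}, $\dim H=d+2$ and $\dim H^2(\Sigma,W)=d$. By Lemma \ref{tame}(ii) we can choose $\lambda_1,\dots,\lambda_r$ such that $t\mapsto h_t:=\sum u_it_ih_{\sigma_i}$ maps onto the space of all alternating forms on $H$.

Let $R$ be the local ring at $t=0$ of $\oo[[t_1/p,\dots,t_r/p]][1/p]$. Over $R$, the cohomology of $V\otimes\xi_{0,t}$ is computed by a map
\begin{equation}\label{complex}
A:R^{d+2}\to R^d,\qquad A(0)=0 .
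\end{equation}
Let $A_1(t)$ be its linear part. The kernel of $A_1(t)$ consists of the classes which deform to first order in the direction $t$. By Lemma \ref{tame}(i),
\begin{equation}\label{orth}
h_t(\ker A_1(t),H_0)=0 .
\end{equation}
So $A_1(t)$ has rank $d$ unless $H_0$ meets the radical of $h_t$. Having a given vector in the radical imposes $d+1$ conditions on $h_t$, and $\dim\mathbb{P}(H_0)=d-1$. The maximal minors of $A_1$ therefore generate an ideal of height at least $2$. They lie in the initial ideal of the ideal $I$ of maximal minors of $A$, so $I$ has height at least $2$ as well.

Near the origin and outside the zero locus of $I$, the map $\res_p$ identifies $\ker A$ with the subbundle $\sL(t)$. By Proposition \ref{stepA}, applied at each point, $s(\xi_{0,t})$ is a section of this subbundle. Since $R$ is normal and $I$ has height at least $2$, this section extends to an element $\kappa\in\ker A\subset R^{d+2}$. Then $\res_p\kappa(0)\neq0$, so $\kappa(0)\notin H_0$. But $A\kappa=0$ gives $A_1(t)\kappa(0)=0$ for all $t$. By \eqref{orth}, $\kappa(0)$ is orthogonal to $H_0$ for every alternating form on $H$. This is impossible when $H_0\neq0$.
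\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s_\chi\neq0$, so that $\chi$ has sign $w_\infty$. Take $Q=\emptyset$ and $\xi=\chi$. The group $\Sel(H_\cO,V)^\chi$ is the preimage of $H^1_f$ in $H^1(\Sigma,V\otimes\chi)$. If $\chi^2\neq1$, assertion (2) follows from Propositions \ref{stepB} and \ref{stepA}.

If $\chi^2=1$, deform $\chi$ using four primes with admissible Frobenius. Every point $t\neq0$ in a Zariski neighbourhood of the origin satisfies \eqref{standing}. By Proposition \ref{stepB}, the map \eqref{complex} is surjective at these points. On the other hand, a proper ideal generated by the maximal minors of a $d\times(d+2)$ matrix has height at most $3$, by the theorem of Eagon and Northcott. Since $\dim R=4$, we conclude that $d=0$. So the $\sL(t)$ form a subbundle near $0$. By Proposition \ref{stepA} and continuity, $\sL(0)$ contains $s_\chi$ and lies in the family opposite to $H^1_f$. This proves (2).

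For (1), let $\underline{s}_\chi\in\Sel(H_\cO,V)^\chi$ be the class restricting to $s_\chi$ if $s_\chi\neq0$, and zero otherwise. Put $\underline{s}_\Psi=\#\Pic^+(\cO)^{-1}\sum_\chi\underline{s}_\chi$. The reciprocity law follows by Fourier inversion. It is a system of linear equations, so it also has a solution over the original field of coefficients.
\end{proof}

\section{Particular cases}\label{S7}

\subsection{The case $N^-=1$}\label{S71}

Here $\Gamma_0=\Gamma_0(N/p)$, and the cusps provide families of geodesics attached to $K$. Let $\gamma=\mat abcd\in\Gamma$ be conjugate to some $\gamma_\Psi$, and let $u$ be an eigenvalue of $\gamma$. Let $i$ run through positive integers $i\neq1$ tending to $1$ in $\hat\Z$, and let $\gamma_i=\gamma\mat1{*}01$ be the matrix of trace $u^i+u^{-i}$. These matrices eventually lie in $\Gamma$, and they tend to $\gamma$ adelically. So they generate fields isomorphic to $K$, and the corresponding embeddings have the same conductor as $\Psi$ at the primes dividing $N$. They all send $\infty$ to $a/c$. In the coordinate $X=cz-a$ on $\mathbb{P}^1$, the quadratic form of $\gamma_i$ is proportional to
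\begin{equation}\label{form}
X^2+(u^i+u^{-i})X+1 .
\end{equation}

\begin{proposition}\label{NV}
If $N^-=1$, hypothesis \emph{(NV)} holds for both signs.
\end{proposition}

\begin{proof}
Take $\gamma=\gamma_\Psi\in\Gamma_0$. Under conjugation by $\mat10y1$, the entry $c$ grows quadratically in $y$ and $a-d$ grows linearly. So we may assume $0<2|a\pm d|<|c|$. Then
\[
\zeta:=e^{2\pi ia/c}-e^{-2\pi id/c}
\]
has non-zero real and imaginary parts.

View $f_x^\circ=\sum a_rq^r$ as a complex form; its coefficients are real. Consider the linear form $\mathsf{I}(P)=\int_{a/c}^{\infty}f_x^\circ(z)P(X)\,dz$ on real polynomials. Its real and imaginary parts are, up to sign, the values at every $\gamma_i$ of the two Eichler--Shimura cocycles of signs $\pm$. We compute $\mathsf{I}(X^{2m})$ term by term, and $\mathsf{I}(1)$ likewise after the substitution $z\mapsto\gamma z$. This gives
\[
\mathsf{I}(X^{2m}+1)=\frac{(\sqrt{-1})^{2m+1}c^{2m}(2m)!}{(2\pi)^{2m+1}}\sum_{r\geq1}\frac{a_r}{r^{2m+1}}\big(e^{2\pi ira/c}-e^{-2\pi ird/c}\big).
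\]
By Deligne's bound, the sum tends to $\zeta$ as $m\to\infty$. So for a large classical $x$, neither part of $\mathsf{I}$ kills $X^{2m}+1$.

This polynomial lies in the span of the $m$-th powers of any infinitely many of the forms \eqref{form}. Hence, for each sign, the geodesic of some $\gamma_i$ has a non-zero period of that sign. Fourier inversion on the class group of its order provides $\chi'$.
\end{proof}

The same families show that Theorem \ref{main}(2) is never vacuous when $N^-=1$.

\begin{proposition}\label{nontrivial}
If $N^-=1$, then for each sign $w_\infty$ there is a ring class character $\chi$ of conductor prime to $N$ with $s_\chi\neq0$.
\end{proposition}

\begin{proof}
Suppose that $J_\Psi=0$ for every $\Psi$ of conductor prime to $N$. By \cite[Proposition 6.1]{RS}, or \cite{Dar} when $k=2$, the class $c_f$ is represented by $\gamma\mapsto\mu\{\infty,\gamma\infty\}$ for a $\Gamma$-invariant modular symbol with values in bounded distributions. The cocycle $\tilde c$ of \eqref{ctilde} then takes values in $\bP_{2m_0}^*$ on the stabilizer of $\infty$. The first cohomology group of the unipotent radical with these coefficients has no invariants under the diagonal matrices. So we may assume that $\tilde c$ vanishes on the unipotent radical, and then $\tilde c(\gamma_i)=\tilde c(\gamma)$.

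Let $\gamma$ be any $\Gamma$-conjugate of a fixed $\gamma_\Psi$ of conductor prime to $N$. Put $\mu=\mu\{\infty,\gamma\infty\}$, $P_w=(X-w)(wX-1)$ and $w_1=-u$. The function
\[
\tilde c(\gamma)(w\otimes P_w^{m_0})=\tilde c(\gamma)(w_1\otimes P_w^{m_0})+\int\log_*\Big(\frac{X-w}{X-w_1}\Big)P_w^{m_0}\,d\mu
\]
is analytic near $w_1$. It vanishes at the points $-u^i$, hence identically. The first term on the right is a polynomial of degree at most $2m_0$ in $w$. Differentiate $2m_0+1$ times, using $wX-1=(X^2-1)-X(X-w)$. We find
\[
\mu\Big(\mathsf{D}\frac1{X-w}\Big)=0,\qquad\mathsf{D}=\sum_{l=0}^{m_0}c_l\,(X^2-1)^{m_0-l}X^l\,\partial_X^{m_0-l},\qquad c_0\neq0 .
\]
By analytic continuation this holds on the whole $p$-adic upper half-plane. By Morita duality, $\mu\circ\mathsf{D}$ kills all compactly supported locally analytic functions on $\Q_p$. The operator $\mathsf{D}$ is locally surjective away from $X=\pm1$. So $\mu$ is supported in $\{1,-1,\infty\}$.

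The distribution $\mu$ is invariant under the common stabilizer in $\Gamma$ of $X=0$ and $X=\infty$. This group contains $X\mapsto p^{2e}X$ for some $e>0$, so $\mu$ is supported at $\infty$. Since $\mu$ kills polynomials, its harmonic cocycle is zero, and since $\mu$ is bounded, $\mu=0$. Thus the cocycle vanishes on the normal subgroup generated by $\gamma_\Psi$. That subgroup has finite index by Margulis' normal subgroup theorem. Hence $c_f=0$, a contradiction.
\end{proof}

\begin{corollary}
If $N^-=1$, the conclusions of Theorem \ref{main} hold unconditionally. For each sign there is a ring class character $\chi$ for which $\Sel(H_\cO,V)^\chi$ has dimension one and is spanned by a class restricting to $s_\chi\neq0$.
\end{corollary}

\subsection{The case $k=2$}\label{S72}

Let $f$ correspond to an elliptic curve $A/\Q$. Up to a common scalar, $s_\Psi$ is then the Kummer image of the Darmon point $P_\Psi\in A(K_p)$ of \cite{Dar,Gr}. Put $P_\chi=\sum_\fa\chi(\fa)P_{\fa\star\Psi}$, viewed in $A(K_p)\,\hat\otimes\,E=H^1_f(K_p,V)$.

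\begin{corollary}\label{elliptic}
Assume that $N^-=1$ or that \emph{(NV)} holds. If $P_\chi\neq0$, then
\[
\dim_E(A(H_\cO)\otimes E)^\chi\leq1 .
\]
Equality holds if and only if the $\chi$-part of the rational $p$-adic Tate module of the Tate--Shafarevich group of $A/H_\cO$ vanishes. In that case $P_\chi$ is the image of a generator of $(A(H_\cO)\otimes E)^\chi$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{main} with the descent exact sequence.
\end{proof}

\begin{remark}
By Proposition \ref{linear} with $j=0$, hypothesis (NV) holds in any weight as soon as $J_1+J_2\neq0$ for one ring class character of sign $-w_\infty$, the periods being computed with that sign. For elliptic curves this is the weak non-vanishing hypothesis of \cite{DR2}. It is deduced there from the existence of a quadratic character $\nu$, with prescribed values at $-1$ and $p$, such that $L(A,\nu,1)\,L'(A,\nu\left(\frac{D_K}{\cdot}\right),1)\neq0$. When $N^->1$ the root numbers can be adjusted at a prime dividing $N^-$, and \cite[Theorem 1.2]{BT}, applied to suitable twists of $A$, provides such a $\nu$. Granting that recent preprint, Corollary \ref{elliptic} holds for every $N^-$ with no hypothesis.
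\end{remark}

\end{document}
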